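# Online edge colouring and online matching with a square-root error term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the number of colours needed by a randomised online algorithm to edge-colour an $n$-vertex graph of maximum degree $\Delta$, when the edges arrive in an arbitrary fixed order. We show that $\Delta+O(\sqrt\Delta\log\Delta)$ colours suffice whenever $\Delta\ge(\log n)^2$. The error term is optimal up to the factor $\log\Delta$, and improves on the $\Delta^{3/4+o(1)}$ of Blikstad, Svensson, Vintan and Wajc. We deduce this from a nearly optimal theorem on rounding fractional matchings online. We also obtain a version for list colouring.

## 1. Introduction

Online edge colouring has received much attention over the last three decades; its history is reviewed in Section 1.2. The edges of a graph of maximum degree $\Delta$ are revealed one at a time. Each must be given its final colour on arrival, and incident edges must receive different colours. Most work concerns the leading term in the number of colours, which is now known to be $\Delta$ unless $\Delta$ is very small. Our subject is the second term. The best bounds known to us place its exponent between $1/2$ and $3/4$, and we shall show that it is $1/2$.

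A closely related problem asks for a single colour class, that is, a random matching which contains every edge with probability nearly $1/\Delta$. This problem suits martingale methods, and results about it transfer to colourings with little loss. We therefore begin with matchings.

Throughout, graphs are simple and logarithms are natural. The input is fixed before the algorithm makes any random choices (the adversary is *oblivious*). The algorithm is told $n$, and either $\Delta$ or the parameter $\varepsilon$ below.

### 1.1. Our result for online matchings

Suppose that each edge $e$ arrives with a value $y_e\in(0,\varepsilon]$, and that $\sum_{e\ni v}y_e\le1$ for every vertex $v$. We call this an *$\varepsilon$-fractional matching*. The algorithm must decide at once whether to add $e$ to its matching $M$, and aims to do so with probability at least $(1-\sigma)y_e$, for a small loss $\sigma$.

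Blikstad, Svensson, Vintan and Wajc [4] achieved $\sigma=O(\varepsilon^{1/4}\log^{1/2}(1/\varepsilon))$. In the other direction, a result of Cohen and Wajc [8] on regular bipartite graphs shows that $\sigma=\Omega(\varepsilon^{1/2})$ is necessary. We prove that the lower bound has the correct exponent.

**Theorem 1.1.** *There is an absolute constant $C_0$ such that, for every $\varepsilon\in(0,1/2]$, some randomised online algorithm turns each $\varepsilon$-fractional matching into a matching $M$ with*
$$\mathbb P(e\in M)\ \ge\ \big(1-C_0\sqrt\varepsilon\log(1/\varepsilon)\big)\,y_e\qquad\text{for every edge }e.$$
*The number of arithmetic operations it performs is polynomial in $n$ and $1/\varepsilon$.*

### 1.2. Results for online edge colouring

Offline, $\Delta+1$ colours suffice by Vizing's theorem. Online, the greedy algorithm uses at most $2\Delta-1$. In 1992 Bar-Noy, Motwani and Naor [2] showed that this cannot be improved when $\Delta$ is very small in terms of $n$. They conjectured that $(1+o(1))\Delta$ colours suffice when $\Delta\gg\log n$.

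The conjecture was proved by Cohen, Peng and Wajc [7] for bipartite graphs with one-sided vertex arrivals, and by Bhattacharya, Grandoni and Wajc [3] for edges arriving in random order. For arbitrary orders, Kulkarni, Liu, Sah, Sawhney and Tarnawski [13] obtained $(\frac e{e-1}+o(1))\Delta$ colours. The full conjecture was then proved in [4], with
$$\Delta+O\big(\Delta^{3/4}\log^{1/2}\Delta+\Delta^{2/3}\log^{1/3}n\big)$$
colours. The same authors [5] later obtained $(1+o(1))\Delta$ colours for $\Delta\gg\sqrt{\log n}$, and deterministically for $\Delta\gg\log n$. The known lower bound is $\Delta+\Omega(\sqrt\Delta)$, see [7].

Our main result closes the polynomial gap between these bounds.

**Theorem 1.2.** *There is an absolute constant $C$ such that, for all $n>\Delta\ge2$, some randomised online algorithm edge-colours every $n$-vertex graph of maximum degree at most $\Delta$ using, with probability at least $1-1/n$, at most*
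$$\Delta+C\sqrt\Delta\log\Delta+C\log n\cdot\log\Big(2+\frac{\Delta}{\log n}\Big)$$
*colours.*

In particular, $\Delta+O(\sqrt\Delta\log n)$ colours always suffice. Let $\chi_{\rm on}(n,\Delta)$ be the least $Q$ for which some online algorithm uses at most $Q$ colours, with probability at least $3/4$, on each such input.

**Corollary 1.3.** *There are absolute constants $c,C>0$ such that, for $\Delta\ge10^4$ and $2\Delta^2\le n\le e^{\sqrt\Delta}$,*
$$c\sqrt\Delta\ \le\ \chi_{\rm on}(n,\Delta)-\Delta\ \le\ C\sqrt\Delta\log\Delta .$$

**Remark 1.4.** The lower bound is not new, but we include a short proof with an explicit number of vertices. We do not remove the remaining factor $\log\Delta$. Theorem 1.2 gives nothing new for $\Delta=O(\log n)$, where the result of [5] is stronger.

### 1.3. Our result for list colouring

In the list version, each edge arrives with its own set of permitted colours. Lists of size $(1+o(1))\Delta$ suffice when $\Delta\gg\log n$, by [4]. Here too we obtain a square-root error term.

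**Theorem 1.5.** *There is an absolute constant $C$ such that, for all $n>\Delta\ge2$, the following holds. If every list has size at least $\Delta+C\sqrt\Delta\,(\log\Delta+\sqrt{\log n})$, then some randomised online algorithm finds a proper edge colouring from the lists with probability at least $1-1/n$.*

For comparison, the offline bound of Molloy and Reed [14], which does not depend on $n$, is $\Delta+O(\sqrt\Delta\log^4\Delta)$.

### 1.4. An informal discussion of the method

We start from the construction of [4]. Each unmatched vertex has a *budget*, which decreases whenever the vertex survives a chance of being matched. Its *weight* is the reciprocal of its budget, and matched vertices have weight $0$. When $vw$ arrives, the budget of $v$ falls by $y_{vw}$ times the weight of $w$. To achieve loss $\sigma$, one needs the total of these payments to be concentrated to within $\sigma$. Weights have mean $1$ and may be as large as about $1/\sigma$. Heuristically, there are three obstacles.

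**Worst-case variance.** The quadratic variation of the total payment is always $O(\varepsilon/\sigma^2)$. For this to be at most $\sigma^2$ one needs $\sigma\gtrsim\varepsilon^{1/4}$.

**Typical variance.** Few neighbours really reach weight $1/\sigma$, and the quadratic variation is usually $O(\varepsilon/\sigma)$. This leads to $\sigma\gtrsim\varepsilon^{1/3}$.

**Scarcity.** Both ends of a late edge are unmatched with probability about $\sigma^2$, and this must exceed $\varepsilon$. So $\sigma\gtrsim\varepsilon^{1/2}$.

To pass the first obstacle we use the strategy which Alvarado, Gonçalves de Oliveira and Griffiths [1] applied to triangle counts in $G(n,m)$. One truncates the large increments, proves a separate tail bound for the sum of squares which governs the quadratic variation, and then applies Freedman's inequality with the *likely* quadratic variation. The truncated part is bounded separately.

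The second obstacle is a real fluctuation. In [1], one source of fluctuation is eliminated by fixing the number of edges. An online algorithm cannot condition in this way, so we instead steer each budget towards a deterministic path. This feedback is the main new ingredient. Steering one end of an edge disturbs the other end, and we choose the feedback so that the total disturbance at a vertex is a harmonic sum, whatever the order of the edges.

Three further devices are borrowed. Dividing by the probability that an edge is available is standard in online contention resolution, see [10]. The last-exit argument in Section 4.2 is a form of the critical interval method [6]. Colouring by successive online matchings goes back to [7].

### 1.5. Overview of the article

Section 2 contains the inequalities we need and defines the matching process. In Section 3 we bound sums of weights, and in Section 4 we prove Theorem 1.1. The transfer to colourings, which proves Theorems 1.2 and 1.5, is in Section 5. The lower bound is proved in Section 6, and we finish with some questions in Section 7.

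## 2. Auxiliary results and inequalities

### 2.1. Chernoff inequalities

If $S$ is a sum of independent non-negative random variables $S_i$, then for $a>0$,
$$\mathbb P(S\le\mathbb ES-a)\le\exp\Big(\frac{-a^2}{2\sum_i\mathbb E S_i^2}\Big).\tag{2.1}$$
This follows from the exponential moment method, as $e^{-x}\le1-x+x^2/2$ for $x\ge0$.

Next, suppose that a random variable $S$ and an event $\mathcal N$ satisfy $\mathbb E[1_{\mathcal N}\theta^S]\le e^{(\theta-1)\mu}$ for all $\theta\ge1$. The usual proof of Chernoff's inequality [12, Theorem 2.1] gives
$$\mathbb P(\mathcal N\text{ and }S\ge\mu+a)\le\exp\Big(\frac{-a^2}{2\mu+2a/3}\Big).\tag{2.2}$$
This applies in particular to sums of independent $[0,1]$-valued variables, with $\mu=\mathbb ES$.

### 2.2. A martingale deviation inequality

**Lemma 2.1** (Freedman [11]). *Let $(S_i)$ be a martingale with respect to $(\mathcal F_i)$, whose increments have absolute value at most $r$. Let $V(i)=\sum_{k\le i}\mathbb E[(S_k-S_{k-1})^2\mid\mathcal F_{k-1}]$ be its quadratic variation. Then, for $a,\beta>0$,*
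$$\mathbb P\big(S_i-S_0\ge a\text{ and }V(i)\le\beta\text{ for some }i\big)\le\exp\Big(\frac{-a^2}{2(\beta+ra)}\Big).$$

### 2.3. The matching process and its martingales

Set
$$\ell:=\log(1/\varepsilon),\qquad A:=2000\sqrt\varepsilon\,\ell,\qquad\sigma:=6A,\qquad\kappa:=\frac1{10\ell}.$$
We prove Theorem 1.1 with loss $2\sigma$, so we may assume that $\sigma<1/2$. This forces $\varepsilon<10^{-6}$, and hence
$$\ell\ge1,\qquad\sigma^2\ge10^8\varepsilon,\qquad\varepsilon\ell/\sigma\le10^{-7}A,\qquad\kappa A/\sigma\le1/60.\tag{2.3}$$

Let the edges be $e_1,\dots,e_m$, in order of arrival, and put $y_i:=(1-\sigma)y_{e_i}$. The process depends on deterministic *rates* $z_1,\dots,z_m\ge0$, which will be chosen in Section 4. Define
$$f_v(t):=1-\sum_{i\le t:\,v\in e_i}y_i,\qquad g_v(t):=1-\sum_{i\le t:\,v\in e_i}z_i .$$
Note that $f_v$ is non-increasing and that $f_v(t)\ge\sigma$.

Each vertex has a random *budget* $R_v(t)\in(0,1]$, with $R_v(0)=1$. Its *weight* and *deviation* are
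$$W_v(t):=\frac{1_{v\text{ is unmatched at time }t}}{R_v(t)},\qquad D_v(t):=R_v(t)-g_v(t).$$
The truncated deviation $D'_v(t)$ is the point of $[-A,A]$ nearest to $D_v(t)$. An unmatched vertex is *frozen* at time $t$ if $D_v(i)<-A$ for some $i\le t$, and is *active* otherwise.

**Step $i$ of the process.** Let $e_i=uv$. With all quantities evaluated at time $i-1$, set
$$Y_i:=1_{u,v\text{ active}}\;W_uW_v\Big(1+\frac{\kappa D'_u}{f_v}+\frac{\kappa D'_v}{f_u}\Big),\qquad P_i:=\min\{z_iY_i,1/2\}.\tag{2.4}$$
With probability $P_i$, add $e_i$ to $M$. Otherwise, multiply $R_u$ and $R_v$ by $1-P_i$. Budgets change in no other way.

By (2.3), the bracket in (2.4) lies in $[29/30,31/30]$. Clearly $M$ is a matching, and a frozen vertex stays frozen.

Let $\mathcal F_i$ record the first $i$ steps, and let $\xi_i$ be the indicator that $e_i\in M$. Then
$$W_v(t)=1+\sum_{i\le t:\,v\in e_i}W_v(i-1)\,\frac{P_i-\xi_i}{1-P_i},$$
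so each $W_v$ is a martingale with mean $1$. Before the edge $uv$ arrives, each step can change at most one of $W_u$ and $W_v$, so their product is also a martingale until then. Thus
$$\mathbb E[W_u(i-1)W_v(i-1)]=1\qquad\text{when }e_i=uv.\tag{2.5}$$

## 3. Sums of weights

Fix distinct vertices $w_1,\dots,w_d$, times $s_1,\dots,s_d\in\{0,\dots,m\}$ and coefficients $\alpha_1,\dots,\alpha_d\ge0$. Suppose that there are constants $B_j$ such that $W_{w_j}(i)\le B_j$ almost surely for all $i\le s_j$. Put $\nu:=\sum_j\alpha_j^2B_j$, and let $\rho>0$ satisfy $\rho\ge\max_j\alpha_jB_j$.

**Proposition 3.1.** *Let $b\ge1$. With probability at least $1-3e^{-b}$,*
$$\Big|\sum_j\alpha_j\big(W_{w_j}(s_j)-1\big)\Big|\le5\sqrt{\nu b}+22\rho b .$$

The point is that $\nu$ involves $B_j$, where a worst-case bound would involve $B_j^2$. Write $U_j(i):=W_{w_j}(\min\{i,s_j\})$, and define
$$T_j(i):=\sum_{k\le i}\mathbb E\big[(U_j(k)-U_j(k-1))^2\mid\mathcal F_{k-1}\big],\qquad T(i):=\sum_j\alpha_j^2T_j(i).$$
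At step $i$, only the indices $j$ with $w_j\in e_i$ are affected, and there are at most two of them. We need the following bound on the sum of squares $T$.

**Lemma 3.2.** *Let $b\ge1$ and $\beta:=2\nu+50\rho^2b$. Then $\mathbb P(T(m)>\beta)\le e^{-b}$.*

Let us first deduce the proposition.

*Proof of Proposition 3.1.* The martingale $S_i:=\sum_j\alpha_jU_j(i)$ has increments of absolute value at most $2\rho$. Since $(x+x')^2\le2x^2+2x'^2$, its quadratic variation is at most $2T$.

Let $a:=3\sqrt{\beta b}$, which is at most $5\sqrt{\nu b}+22\rho b$. Since $\rho\sqrt b\le\sqrt\beta/7$, we have $2(2\beta+2\rho a)\le6\beta$. By Lemma 2.1, applied to $S$ and $-S$, the probability that $|S_m-S_0|\ge a$ and $T(m)\le\beta$ is at most $2e^{-b}$. Lemma 3.2 completes the proof. ∎

*Proof of Lemma 3.2.* Both $U_j$ and $U_j^2-T_j$ are martingales, and hence so is
$$N(i):=T(i)+\sum_j\alpha_j^2\,U_j(i)\big(B_j-U_j(i)\big).$$
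We have $N(0)\le\nu$ and $N(i)\ge T(i)$.

Let $H_i$ be the change at step $i$ in the sum over $j$. As $T$ is predictable, $N(i)-N(i-1)=H_i-\mathbb E[H_i\mid\mathcal F_{i-1}]$. The function $x(B_j-x)$ is $B_j$-Lipschitz on $[0,B_j]$. So $H_i$ has at most two non-zero terms, and term $j$ has absolute value at most
$$\rho\,\alpha_j|U_j(i)-U_j(i-1)|\le\rho^2 .$$
It follows that the increments of $N$ are bounded by $4\rho^2$, and that its quadratic variation is at most $2\rho^2T$.

Suppose that $T(m)>\beta$, and let $i$ be minimal with $T(i)>\beta$. The increments of $T$ are at most $2\rho^2$, so $T(i)\le2\beta$. Thus at time $i$ the quadratic variation of $N$ is at most $4\rho^2\beta$, while $N(i)-N(0)\ge\beta/2$. By Lemma 2.1, this has probability at most
$$\exp\Big(\frac{-\beta^2/4}{2(4\rho^2\beta+2\rho^2\beta)}\Big)=\exp\Big(\frac{-\beta}{48\rho^2}\Big)\le e^{-b}.\qquad∎$$

## 4. Online matchings – upper bounds on the loss

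In this section we prove Theorem 1.1. The law of $Y_i$ is determined by the input up to step $i$ and by $z_1,\dots,z_{i-1}$. We call the rate $z_i$ *calibrated* if
$$(1-\varepsilon)y_i\le z_i\,\mathbb EY_i\le y_i .$$
The process is *tame up to time $t$* if, for every $1\le i\le t$,

- the rate $z_i$ is calibrated, and $y_i/2\le z_i\le2y_i$;
- almost surely, $z_iY_i\le1/2$, and $W_v(i)\le4/f_v(i)$ for all $v$.

In this case $P_i=z_iY_i$ and $\mathbb P(e_i\in M)\in[(1-\varepsilon)y_i,y_i]$ for all $i\le t$. The main work is in the following statement.

**Proposition 4.1.** *If the process is tame up to time $t$, then for every vertex $v$,*

1. *$v$ is frozen at time $t$ with probability at most $\varepsilon^2$, and*
2. *$g_v(t)\ge f_v(t)-2A$.*

We first show how the theorem follows.

**Lemma 4.2.** *Suppose that the process is tame up to time $t<m$. Then $Y_{t+1}\le5/\sigma^2$ and $0.9\le\mathbb EY_{t+1}\le1.1$. If $z_{t+1}$ is calibrated, then the process is tame up to time $t+1$.*

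*Proof.* By Proposition 4.1(2), a vertex $v$ which is active at time $t$ has
$$R_v(t)\ge g_v(t)-A\ge f_v(t)-3A\ge f_v(t)/2 .$$
So $W_v(t)\le2/f_v(t)$, which gives $Y_{t+1}\le5/\sigma^2$.

Let $e_{t+1}=uv$. The product $W_u(t)W_v(t)$ is at most $16/\sigma^2$, and it vanishes if $u$ or $v$ is matched. By (2.5) and Proposition 4.1(1),
$$0.9\le\tfrac{29}{30}\big(1-32\varepsilon^2/\sigma^2\big)\le\mathbb EY_{t+1}\le\tfrac{31}{30}.$$

A calibrated $z_{t+1}$ therefore lies in $[y_{t+1}/2,2y_{t+1}]$, and $z_{t+1}Y_{t+1}\le10\varepsilon/\sigma^2\le1/2$. Finally, only active vertices can change weight at step $t+1$, and their weights at most double. So every vertex $w$ has $W_w(t+1)\le4/f_w(t)\le4/f_w(t+1)$. ∎

*Proof of Theorem 1.1.* The process is trivially tame up to time $0$. By Lemma 4.2 and induction, the online choice $z_i=y_i/\mathbb EY_i$ gives $\mathbb P(e_i\in M)=(1-\sigma)y_{e_i}$ for all $i$.

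For an efficient algorithm we estimate $\mathbb EY_i$ instead. When $e_i$ arrives, simulate $\lceil30\varepsilon^{-3}\log(2n^2/\varepsilon)\rceil$ fresh independent runs of the first $i-1$ steps, with the rates already chosen. Let $\bar Y_i$ be the average value of $Y_i$ in these runs. Set $z_i:=(1-\varepsilon/3)y_i/\bar Y_i$, or $z_i:=0$ if $\bar Y_i=0$.

If the earlier rates are calibrated, then $\varepsilon Y_i\in[0,1]$ and $\mathbb EY_i\ge0.9$. By (2.1) and (2.2), with probability at least $1-\varepsilon/n^2$ we have $|\bar Y_i-\mathbb EY_i|\le\varepsilon\,\mathbb EY_i/3$, and then $z_i$ is calibrated. So all rates are calibrated with probability at least $1-\varepsilon$.

The real run uses its own random bits, so we may condition on the simulations and treat the rates as deterministic. Hence
$$\mathbb P(e_i\in M)\ge(1-\varepsilon)^2(1-\sigma)y_{e_i}\ge(1-2\sigma)y_{e_i}.\qquad∎$$

It remains to prove Proposition 4.1. For the rest of the section we assume that the process is tame up to time $t$, and we fix a vertex $v$.

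### 4.1. Controlling the weights of the neighbours

Let $i_1<\dots<i_d\le t$ be the steps whose edge contains $v$, and write $e_{i_j}=vw_j$. The $w_j$ are distinct, since the graph is simple. We abbreviate $y_{i_j}$ and $z_{i_j}$ to $y_{(j)}$ and $z_{(j)}$, and set
$$X_j:=W_{w_j}(i_j-1),\qquad\phi_j:=f_{w_j}(i_j-1),\qquad\psi_j:=f_v(i_j-1).$$
We also define the deterministic coefficients
$$\alpha_j^\pm:=z_{(j)}\Big(1\pm\frac{\kappa A}{2\phi_j}\mp\frac{\kappa A}{\psi_j}\Big)\in[0,3y_{(j)}].$$

**Lemma 4.3.** *There is an event $\mathcal E$, of probability at least $1-\varepsilon^2$, on which every interval $I\subseteq\{1,\dots,d\}$ satisfies*
$$\sum_{j\in I}\big(z_{(j)}-\alpha_j^-X_j\big)\ge-\frac{3A}{10}\qquad\text{and}\qquad\sum_{j\in I}\big(z_{(j)}-\alpha_j^+X_j\big)\le\frac{3A}{10}.$$

*Proof.* Put $\Theta_I:=\sum_{j\in I}y_{(j)}/\phi_j$. Let $\mathcal E$ be the event that, for both signs and all intervals $I$,
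$$\Big|\sum_{j\in I}\alpha_j^\pm(X_j-1)\Big|\le\frac A5+\frac{\kappa A}4\Theta_I.\tag{4.1}$$

We first check that $\mathcal E$ implies the stated bounds. Since $y_{(j)}/\psi_j\le\log\big(\psi_j/(\psi_j-y_{(j)})\big)$, telescoping gives
$$\sum_{j\le d}\frac{z_{(j)}}{\psi_j}\le2\log(1/\sigma)\le\ell .$$
Using also $z_{(j)}\ge y_{(j)}/2$, we obtain
$$\sum_{j\in I}\big(z_{(j)}-\alpha_j^-\big)=\sum_{j\in I}\big(\alpha_j^+-z_{(j)}\big)\ge\frac{\kappa A}4\Theta_I-\frac A{10}.$$
Together with (4.1), this gives both bounds.

We now estimate $\mathbb P(\mathcal E)$. Fix a sign and an interval $I$. Apply Proposition 3.1 to the indices in $I$, with $s_j=i_j-1$, $B_j=4/\phi_j$, $\rho=12\varepsilon/\sigma$ and $b=6\ell$. Here $\nu\le36\varepsilon\Theta_I$. So, with probability at least $1-3\varepsilon^6$, the left side of (4.1) is at most
$$\sqrt{5400\,\varepsilon\ell\,\Theta_I}+\frac{1584\,\varepsilon\ell}\sigma\ \le\ \frac A{20}+\frac{27000\,\varepsilon\ell}A\Theta_I+\frac A{20}\ \le\ \frac A{10}+\frac{\kappa A}4\Theta_I.\tag{4.2}$$
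We used $\sqrt x\le A/20+5x/A$, then (2.3), and finally $A^2=4\cdot10^6\varepsilon\ell^2$.

As $d$ may be large, we cannot take a union bound over all intervals. Instead, split $\{1,\dots,d\}$ into at most $2/\varepsilon$ consecutive blocks, on each of which $\sum y_{(j)}\le2\varepsilon$. The bound (4.2) holds for both signs and all unions of consecutive blocks, except with probability $2\cdot4\varepsilon^{-2}\cdot3\varepsilon^6\le\varepsilon^2$.

Any interval consists of such a union, possibly empty, and parts of at most two further blocks. Since $|X_j-1|\le4/\sigma$, these parts contribute at most $48\varepsilon/\sigma\le A/10$. This proves (4.1). ∎

### 4.2. Controlling $D_v$

Write $D_{(j)}:=D_v(i_j)$ and $D_{(0)}:=0$, and note that $D_v$ changes only at the steps $i_j$. Let $X'_j:=X_j$ if $w_j$ is active at time $i_j-1$, and $X'_j:=0$ otherwise. The contribution removed by freezing is
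$$\Lambda:=\sum_{j\le d}\alpha_j^+(X_j-X'_j),$$
a sum of non-negative terms.

**Lemma 4.4.** *On $\mathcal E$, the vertex $v$ is not frozen at time $t$. If it is unmatched at that time, then $D_v(t)\le A+\Lambda$.*

*Proof.* Suppose that $v$ is active at time $i_k-1$ and unmatched at time $i_k$. Then, for each $j\le k$, the budget of $v$ falls at step $i_j$ by $R_v(i_j-1)P_{i_j}$. By (2.4),
$$D_{(j)}-D_{(j-1)}=z_{(j)}-z_{(j)}X'_j\Big(1+\frac{\kappa D'_v(i_j-1)}{\phi_j}+\frac{\kappa D'_{w_j}(i_j-1)}{\psi_j}\Big).$$
In particular $|D_{(j)}-D_{(j-1)}|\le10\varepsilon/\sigma\le A/20$. Since $|D'_{w_j}|\le A$ and $0\le X'_j\le X_j$, we also have
$$D_{(j)}-D_{(j-1)}\ge z_{(j)}-\alpha_j^-X_j\qquad\text{if }D_{(j-1)}<-A/2,\tag{4.3}$$
$$D_{(j)}-D_{(j-1)}\le z_{(j)}-\alpha_j^+X_j+\alpha_j^+(X_j-X'_j)\qquad\text{if }D_{(j-1)}>A/2.\tag{4.4}$$

If $D_{(k)}<-A/2$, let $h<k$ be the last index with $D_{(h)}\ge-A/2$. Sum (4.3) over the possibly empty interval $\{h+2,\dots,k\}$ and apply Lemma 4.3. This gives
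$$D_{(k)}\ge-\frac A2-\frac A{20}-\frac{3A}{10}>-A .$$
So $v$ does not freeze at step $i_k$. As $k$ was arbitrary, $v$ is not frozen at time $t$.

If $D_{(k)}>A/2$, the same argument with (4.4) gives $D_{(k)}\le17A/20+\Lambda$. Taking $k=d$ proves the second assertion, which is trivial if $d=0$. ∎

Notice that (4.3) holds whether or not the neighbours of $v$ are frozen. So failure probabilities do not accumulate from vertex to vertex, which is why the loss in Theorem 1.1 does not depend on $n$.

*Proof of Proposition 4.1.* Part (1) follows, for every vertex, from Lemmas 4.3 and 4.4.

For part (2), note that $X_j\ne X'_j$ only if $w_j$ is frozen at time $i_j-1$, and hence at time $t$. By part (1),
$$\mathbb E\Lambda\le\sum_j3y_{(j)}\cdot\frac4\sigma\cdot\varepsilon^2\le\frac{12\varepsilon^2}\sigma .$$
Each edge $e_i$ with $i\le t$ is chosen with probability at most $y_i$, and $\mathbb EW_v(t)=1$. Therefore
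$$f_v(t)\le\mathbb P(v\text{ is unmatched at time }t)=\mathbb E[W_v(t)R_v(t)]=g_v(t)+\mathbb E[W_v(t)D_v(t)].$$
On $\mathcal E$, Lemma 4.4 gives $W_v(t)D_v(t)\le AW_v(t)+4\Lambda/\sigma$. Outside $\mathcal E$ we use $D_v(t)\le1-g_v(t)\le2$. Hence
$$\mathbb E[W_v(t)D_v(t)]\le A+\frac{48\varepsilon^2}{\sigma^2}+\frac{8\varepsilon^2}\sigma\le2A,$$
as required. ∎

## 5. Edge colouring – upper bounds

We now transfer Theorem 1.1 to colourings. For real $x\ge2$, a *matcher of capacity $x$* runs the algorithm of that theorem on the edges offered to it, with $y_e=\varepsilon=1/x$. It rejects outright any edge which would take a degree in its input above $x$, and we then say that it *overflows*. If the offered graph has maximum degree at most $x$, there is no overflow, and each edge is accepted with probability at least
$$\frac1x\Big(1-\frac{C_0\log x}{\sqrt x}\Big).\tag{5.1}$$

We run one matcher per colour, with independent random bits. An arriving edge is offered to the matchers in a fixed order, and takes the colour of the first which accepts it. The whole input of a matcher is determined by the earlier matchers. We may therefore expose the matchers one after another and apply (5.1) conditionally.

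### 5.1. Proof of Theorem 1.2

Let $h:=10\log n$. If $h>\Delta$ then the greedy algorithm uses fewer than $\Delta+h$ colours, so assume that $h\le\Delta$. Define
$$\gamma(x):=\frac{2(h+C_0\sqrt x\log x)}x .$$
Let $x_*:=8h+C_1$, where $C_1$ is a large constant, so that $\gamma$ is decreasing and at most $1/2$ on $[x_*-1,\infty)$. Set
$$x_0:=\Delta+h,\qquad x_{i+1}:=x_i-1+\gamma(x_i),$$
and let $r$ be the first index with $x_r<x_*$. We use matchers of capacities $x_0,\dots,x_{r-1}$, in this order. Edges rejected by all of them are coloured greedily with new colours.

We first bound $r$. Each step decreases $x_i$ by at least $1/2$, so $r\le2x_0\le4n$. Moreover,
$$r\le x_0+\sum_{i<r}\gamma(x_i)\le x_0+2\int_h^{2\Delta}\gamma(x)\,dx=\Delta+O\big(\sqrt\Delta\log\Delta+h\log(2\Delta/h)\big).$$

Let $G_i$ be the graph of edges rejected by the first $i$ matchers. It suffices to show that, with probability at least $1-1/n$, each $G_i$ with $i\le r$ has maximum degree at most $x_i$. Indeed, the greedy stage then uses at most $2x_*=O(h)$ colours.

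Let $\tau$ be the first $i$ for which this fails, with $\tau=\infty$ if there is none. Fix $v$ and put $Z_i:=x_i-\deg_{G_i}(v)$. Then $Z_0\ge h$ and
$$Z_{i+1}-Z_i=\gamma(x_i)-\zeta_i,$$
where $\zeta_i$ is the indicator that the matcher of capacity $x_i$ accepts no edge at $v$.

Condition on the first $i$ matchers, where $i<\min\{r,\tau\}$. Since the accepted edges form a matching, (5.1) gives
$$\mathbb P(\zeta_i=1)\le\frac{Z_i+C_0\sqrt{x_i}\log x_i}{x_i}.$$
If $Z_i\le h$, this is at most $\gamma(x_i)/2$. The conditional expectation of $e^{-(Z_{i+1}-Z_i)}$ is then at most $e^{-\gamma(x_i)}\big(1+(e-1)\gamma(x_i)/2\big)\le1$. If $Z_i>h$, then $e^{-Z_{i+1}}\le e^{1-h}$.

In either case, $e^{-Z_i}$ increases in conditional expectation by at most $e^{1-h}$. Hence
$$\mathbb E\,e^{-Z_{\min\{r,\tau\}}}\le(r+1)e^{1-h}.$$
If $\tau\le r$, then $Z_\tau<0$ for some vertex. By Markov's inequality and a union bound,
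$$\mathbb P(\tau\le r)\le n(4n+1)e^{1-h}\le1/n.\qquad∎$$

### 5.2. Proof of Theorem 1.5

Now let $h:=\lceil C_2(\log\Delta+\sqrt{\log n})\rceil$, for a large constant $C_2$. We show that lists of size exactly $L:=\lceil\Delta+20h\sqrt\Delta\rceil$ suffice. If $h^2\ge\Delta$ then the greedy algorithm succeeds, so assume that $h^2<\Delta$.

When a colour first appears in a list, give it an independent random label. The label has density $(1+h/\sqrt x)/L$ on $[h^2,\Delta]$. With the remaining probability, which is at least $18h^2/L$, the colour is *reserved* instead.

A colour with label $x$ has a matcher of capacity $c(x):=x+h\sqrt x/2$. Since $x+h\sqrt x\le2x$ and $C_2$ is large, the bound (5.1) for this capacity is at least
$$a(x):=\frac1{x+h\sqrt x}.$$
Each edge is offered to the labelled colours in its list, in decreasing order of label. If they all reject it, it is coloured greedily with a reserved colour from its list.

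**The labels.** For an edge $e$ and an integer $k\in[h^2,\Delta]$, let $S_{e,k}$ be the sum of $a(x)$ over the labels $x\ge k$ in the list of $e$. This is a sum of $L$ independent terms, with mean $\int_k^\Delta dx/x=\log(\Delta/k)$. The second moments of the terms add up to $\int_k^\Delta a(x)\,dx/x\le1/k$. By (2.1), except with probability $e^{-h^2/800}$,
$$e^{-S_{e,k}}\le\frac k\Delta\,e^{h/(20\sqrt k)}\le\frac{\mu_k}\Delta,\qquad\text{where }\mu_k:=k+\frac{h\sqrt k}{10}.\tag{5.2}$$
Again by (2.1), a given list has at least $3h^2$ reserved colours, except with probability $e^{-6h^2}$. With probability at least $1-1/(2n)$, these statements hold for all $e$ and $k$, and the labels are distinct and less than $\Delta$. Fix such labels.

**The degrees.** Let $G_k$ be the graph of edges not accepted by any colour of label at least $k$. Let $\mathcal N_k$ be the event that none of these colours overflows.

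Fix a vertex $v$ and a set $J$ of edges at $v$. Suppose that a colour of label $x$ is offered $j$ edges of $J$ and does not overflow; both conditions are determined by the earlier colours. It then rejects all $j$ edges with probability at most $1-ja(x)\le e^{-ja(x)}$. Multiplying over colours and using (5.2),
$$\mathbb P(\mathcal N_k\text{ and }J\subseteq G_k)\le(\mu_k/\Delta)^{|J|}.$$
As in [15], we multiply by $(\theta-1)^{|J|}$ and sum over $J$, to obtain $\mathbb E[1_{\mathcal N_k}\theta^{\deg_{G_k}(v)}]\le e^{(\theta-1)\mu_k}$ for $\theta\ge1$. Since $c(k-1)\ge\mu_k+0.3h\sqrt k$, inequality (2.2) gives
$$\mathbb P\big(\mathcal N_k\text{ and }\deg_{G_k}(v)>c(k-1)\big)\le e^{-h^2/30}.$$

Suppose that some $G_k$ has maximum degree above $c(k-1)$, and take the largest such $k$. A colour with label in $[k'-1,k')$, where $k'>k$, is offered only edges of $G_{k'}$, and so does not overflow. Thus $\mathcal N_k$ holds. By a union bound, such a $k$ exists with probability at most $n^2e^{-h^2/30}\le1/(2n)$.

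Otherwise, the edges which reach the greedy stage form a graph of maximum degree at most $c(h^2)=3h^2/2$. Each of them has at least $3h^2$ reserved colours, so the greedy stage succeeds. ∎

## 6. Edge colouring – the lower bound

We now prove an explicit form of the lower bound of [7]. Together with Theorem 1.2, it gives Corollary 1.3.

**Proposition 6.1.** *Let $\Delta\ge10^4$, $n\ge2\Delta^2$ and $q:=\lfloor\sqrt\Delta/100\rfloor$. For every randomised online algorithm there is an input, with $n$ vertices and maximum degree $\Delta$, on which it uses more than $\Delta+q$ colours with probability at least $1/3$.*

*Proof.* Number the colours in order of first use, and say that the algorithm *succeeds* if it uses only the colours $1,\dots,\Delta+q$. Let $k:=10q$, and let $r\in[\Delta/2,\Delta]$ be a multiple of $k+1$. The input begins with $r$ disjoint stars, each with $\Delta-k$ edges. We consider two continuations.

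**Hubs:** $k$ new vertices are each joined to all $r$ centres.

**Cliques:** the centres are partitioned uniformly at random into sets of size $k+1$, and each set becomes a clique.

Suppose that the stars have been coloured successfully. For $c\le\Delta+q$, let $n_c$ be the number of centres at which the colour $c$ is missing, so that $\sum_cn_c=r(k+q)$. Call this colouring *spread* if $\sum_c\min\{n_c,k\}\ge rk$. In the hub continuation, colour $c$ can be used on at most $\min\{n_c,k\}$ new edges. So success there requires a spread colouring.

Now fix a spread colouring. We have $\sum_c\max\{n_c-k,0\}\le rq$, and so $\sum_{c:\,n_c\ge2k}n_c\le2rq$. Success in the clique continuation requires at least $rk$ pairs $(v,c)$ such that $c$ is missing both at the centre $v$ and at another centre in its clique. The expected number of such pairs is at most
$$2rq+\sum_{c:\,n_c<2k}n_c\,\frac{k(n_c-1)}{r-1}\le2rq+2k^2(k+q)\le\frac{rk}4 .$$
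By Markov's inequality, success has conditional probability at most $1/4$.

If the algorithm fails on the hub input with probability less than $1/3$, then its colouring of the stars is spread with probability more than $2/3$. It then fails on the random clique input with probability at least $1/2$, and so it does for some fixed partition. ∎

## 7. Concluding remarks

The factor $\log\Delta$ in Corollary 1.3 has two sources, each contributing $\sqrt{\log\Delta}$. The feedback strength $\kappa$ must offset the harmonic sum in Lemma 4.3, and the probability of freezing must be polynomially small. We do not know whether either loss is necessary.

**Question 1.** Is $\chi_{\rm on}(n,\Delta)=\Delta+O(\sqrt\Delta)$ when $n$ is polynomial in $\Delta$?

Proposition 3.1 needs the neighbours of a vertex to be fixed in advance. So our argument does not apply to adaptive adversaries, and it does not yield a deterministic algorithm.

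**Question 2.** What is the exponent of the error term for deterministic algorithms, when $n$ is polynomial in $\Delta$?

Finally, one may ask about the simplest algorithm, which gives each edge a uniformly random available colour from a fixed palette. It was analysed for dense graphs and for random orders by Dudeja, Goswami and Saks [9]. It would be interesting to know whether a palette of size $\Delta+\Delta^{1/2+o(1)}$ suffices for it in every fixed order.
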